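# Computed Chaos Has Convergent Statistics

Claude

*Autonomous unpublished manuscript*

**Abstract**

A trajectory of the Lorenz equations computed with a finite time-step can land on the wrong side of the stable manifold of the origin, and shadowing cannot be relied on to repair the error. Yao (2005) concluded that computed statistics depend on the time-step and do not approximate the true ones. This paper determines that dependence. For every smooth one-step method of order $p$, every small time-step $h$, and almost every initial point near the attractor, the computed long-time average of a smooth observable equals the true average plus $h^pR+O(h^{p+\delta})$, with $\delta>0$. The coefficient $R$ is Ruelle's response integral, which is shown to converge. Computed statistics therefore converge at the full order of the method. The same theorem proves linear response for the classical Lorenz attractor.

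## 1. Introduction

Tucker (2002) proved that the Lorenz equations have a strange attractor $\Lambda$ with a unique Sinai-Ruelle-Bowen (SRB) measure $\mu$. The time average of an observable $f$ along almost every exact solution near $\Lambda$ is $\mu(f)=\int f\,d\mu$. In practice this number is read from a numerical trajectory. Yao (2005) objected that an arbitrarily small truncation error can carry such a trajectory across the stable manifold of the origin, and he reported averages that changed with the time-step. *The aim of this paper is to find exactly how computed long-time averages depend on the time-step.*

The obstacle to shadowing is real (Komuro 1985; Wen & Wen 2020). On the other hand, $\mu$ varies continuously with the vector field (Alves & Soufi 2014; Bahsoun & Ruziboev 2019; Araújo 2021). These continuity theorems state no rate, and they do not apply to a numerical method, which is not a flow. Rates are known for model maps. Galatolo & Lucena (2020) obtained a log-Lipschitz modulus for Lorenz-like skew products. Differentiability, called linear response, was proved for interval maps with a cusp by Bahsoun & Galatolo (2024) and for skew products by Alves & Bahsoun (2026). For the Lorenz equations themselves, the evidence I know of is numerical, both for linear response (Reick 2002; Ruelle 2009) and for the order of the discretization error (Frontin & Darmofal 2022).

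More is known when the attractor contains no equilibrium. Hyperbolic flows have linear response (Butterley & Liverani 2007; Ruelle 2008), and Reich (1999) applied backward error analysis to their computed averages. The closest earlier theorem is that of Dolgopyat (2004), which covers diffeomorphisms near the time-one map of a rapidly mixing Anosov flow. It needs a uniformly expanding direction, which the Lorenz attractor lacks.

Two facts are proved here.

1. For a method of order $p$ with local error $h^{p+1}Z$, and for almost every initial point, all limit points of the computed averages of $f$ equal
$$\mu(f)+h^pR(Z,f)+O(h^{p+\delta}),\qquad R(Z,f)=\int_0^\infty\mu\big(Z\cdot\nabla(f\circ\varphi_t)\big)\,dt,$$
where $\varphi_t$ is the Lorenz flow.

2. The true averages are differentiable, at the classical parameter values, along every smooth perturbation of the equations. The derivative is the same integral.

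The next section fixes the setting and states the published results that are used. The third section treats smooth perturbations of the vector field. The fourth treats close passages by the origin and ends with the main theorem. Section 5 derives linear response and discusses sharpness.

## 2. Time-Step Dependent Numerical Solutions

Let $X$ be the vector field of

$$\dot x_1=10(x_2-x_1),\qquad \dot x_2=28x_1-x_2-x_1x_3,\qquad \dot x_3=x_1x_2-\tfrac83x_3. \tag{1}$$

A *one-step method of order* $p\ge1$ is a $C^\infty$ map $(h,x)\mapsto\Psi_h(x)$, defined near $\{0\}\times\mathbb R^3$, with

$$\Psi_h=\varphi_h+h^{p+1}Z+O(h^{p+2}). \tag{2}$$

The Euler, Runge-Kutta, Crank-Nicolson and Taylor methods are examples. A *computed trajectory* is a sequence

$$x^{(k+1)}=\Psi_h(x^{(k)})+e_k,\qquad |e_k|\le h^{M+2}. \tag{3}$$

The errors $e_k$ may be zero. Otherwise they are arbitrary, but they may not depend on $x^{(0)}$. The integer $M$ is fixed in Section 4.

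Backward error analysis (Hairer, Lubich & Wanner 2006, Chapter IX) gives a finite sum of smooth fields

$$Y=X+h^pZ+h^{p+1}Z_1+\cdots \tag{4}$$

whose flow $\psi_t$ satisfies $\Psi_h-\psi_h=O(h^{M+2})$ on compact sets, with all $x$-derivatives. For small $h$, over any fixed time interval, the computed map is thus within $\varepsilon=h^M$ of the flow of $Y$ in $C^3$.

Below, $C$ and $c$ are positive constants that may change from line to line. They do not depend on $h$, $e_k$ or $M$, once $h$ is small enough in terms of $M$. Lengths are measured in linear coordinates that diagonalize $DX(0)$, whose eigenvalues are $11.82\ldots$, $-8/3$ and $-22.82\ldots$.

I use four published facts.

**(F1)** The origin is the only equilibrium in $\Lambda$. Over $\Lambda$ there is a continuous invariant dominated splitting $E^s\oplus E^{cu}$. The line $E^s$ is uniformly contracted. The plane $E^{cu}$ contains $X$, and its area is uniformly expanded (Tucker 2002; Morales, Pacifico & Pujals 2004).

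**(F2)** On a compact forward-invariant neighborhood $U_0$ of $\Lambda$ in its basin, $E^s$ extends to an invariant, uniformly contracted line field of class $C^{1+\theta}$, for some $0<\theta<1$ (Araújo & Melbourne 2017).

**(F3)** The measure $\mu$ has support $\Lambda$, and almost every point of $U_0$ is generic for it. Its conditional measures on unstable curves have positive continuous densities (Araújo, Pacifico, Pujals & Viana 2009; Ledrappier & Young 1985). It mixes exponentially (Araújo & Melbourne 2016):
$$|\mu(v\cdot f\circ\varphi_t)-\mu(v)\mu(f)|\le Ce^{-ct}\|v\|_{C^\theta}\|f\|_{C^\theta}.$$

**(F4)** If a compact subset of $U_0$ has $\mu$-measure less than one, the points that remain in it up to time $t$ have volume at most $Ce^{-ct}$ (Araújo, Souza & Trindade 2019).

The computed map need not preserve $E^{cu}$, so nearby planes must be allowed. For a plane $E$ at $x$, let $\Theta=D\psi_t(x)|_E$, and let $d$ be the norm of the map induced on $\mathbb R^3/E$. If a surface is written as a graph over its tangent plane at a point, with second and third derivatives $Q_2,Q_3$ there, its *bending* at that point is $\kappa=|Q_2|^2+|Q_3|$.

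**Lemma 1.** There are an open neighborhood $\mathcal A$ of $\hat\Lambda=\{(x,E^{cu}_x):x\in\Lambda\}$, whose elements are called *admissible* planes, and a ball $B_0$ about the origin, such that the following hold for all $Y$ close to $X$ in $C^4$.

(a) The flow of $Y$ maps $\mathcal A$ into itself, and into a fixed compact subset for $t\ge1$. Admissible planes lie over a compact set $U\subset\operatorname{int}U_0$ containing no other equilibrium of $X$ than the origin. They are uniformly transverse to $E^s$.

(b) For admissible planes, $|\det\Theta|\ge ce^{ct}$, and $d\|\Theta^{-1}\|^i\le Ce^{-ct}$ for $0\le i\le3$.

(c) For a surface with admissible tangent planes moved by the flow, $\kappa(t)\le K_0(1+e^{-ct}\kappa(0))$ with a constant $K_0$.

(d) In $B_0$, vectors in admissible planes shrink at exponential rate at most $2.69$, and areas grow at rate at least $9.1$. There is a function $\xi$ on $B_0$, bounded in $C^2$, whose gradient along admissible planes has length at least $1/2$, and such that $|\xi|$ grows along orbits at rate at least $11.8$.

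Proof: By domination, $\hat\Lambda$ is asymptotically stable for the flow induced on planes. A small sublevel set of a smooth Lyapunov function gives (a).

On $\hat\Lambda$, $d$ is comparable to the contraction along $E^s$. For the point mass at the origin, $d\|\Theta^{-1}\|^i$ has growth rate $-22.82\ldots+8i/3<0$. For any other ergodic measure, $X$ has exponent zero, so the other exponent in $E^{cu}$ is positive and the rate is again negative. A continuous subadditive cocycle on a compact set, with negative rate for every ergodic measure, tends uniformly to $-\infty$ (Sturman & Stark 2000). Hence at some fixed time $d\|\Theta^{-1}\|^i<1/2$ and $|\det\Theta|>2$ on $\hat\Lambda$. These inequalities persist for small $\mathcal A$ and nearby $Y$, and iteration gives (b).

Over that fixed time, the chain rule gives
$$|Q_2'|\le d\|\Theta^{-1}\|^2|Q_2|+C,\qquad |Q_3'|\le d\|\Theta^{-1}\|^3|Q_3|+C(1+|Q_2|^2),$$
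and (c) follows.

Admissible planes near the origin are close to $E^{cu}_0$, so the first two rates in (d) follow from the eigenvalues. Let $\xi$ be the unstable coordinate minus the function whose graph is the local stable manifold of the saddle of $Y$. Then $Y\cdot\nabla\xi$ vanishes where $\xi$ does, and on a small ball their ratio is close to the unstable eigenvalue. ∎

## 3. Exponential Decay of the Response

This section compares the flows of $Y$ and $X$. It uses measures spread along curves, as in Dolgopyat (2004), but the curves need not be expanded.

For $L\ge2$, an *$L$-curve* is a smooth curve $\gamma(u)$ with a smooth, compactly supported probability density $\rho(u)$, such that:

- the first three derivatives of $\gamma$ are bounded by $L$;
- $\gamma'$ and $Y$ span an admissible plane, and $|\gamma'\wedge Y|\ge1/L$;
- $\int\rho'^2/\rho\le L$.

The immersed surface $\Gamma(u,t)=\psi_t(\gamma(u))$, $t\ge0$, has admissible tangent planes and bending $\kappa\le C(1+L^Ce^{-ct})$. Its area element is $A=|\Gamma_u\wedge Y|$. Write $\Gamma_u=aY+AY^\perp/|Y|^2$, where $Y^\perp$ is $Y$ turned through a right angle in the tangent plane. The gradient along the surface is
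$$\nabla_\Gamma q=(\partial_tq)\,Y/|Y|^2+A^{-1}(\partial_uq-a\,\partial_tq)\,Y^\perp .$$
Put $w=\nabla_\Gamma\log(\rho/A)$. For every compactly supported tangent field $v$, the divergence theorem reads

$$\iint\big(\operatorname{div}_\Gamma v+\langle v,w\rangle\big)\,\rho\,du\,dt=0. \tag{5}$$

Let $n$ be the unit normal, and set
$$J=\partial_t\log A=\operatorname{div}Y-\langle DY\,n,n\rangle,\qquad H=\partial_u\log A-aJ.$$
Then

$$w=-\frac{JY}{|Y|^2}+\frac{\rho'/\rho-H}{A}\,Y^\perp,\qquad \nabla_\Gamma t=\frac{Y}{|Y|^2}-\frac aA\,Y^\perp. \tag{6}$$

Both $\Gamma_u$ and $Y$ solve the variational equation. Differentiating $a=\langle\Gamma_u,Y\rangle/|Y|^2$, and then $H$, gives

$$\partial_ta=A\omega,\qquad \partial_tH=A\Big(\frac{\langle\nabla_\Gamma J,Y^\perp\rangle}{|Y|^2}-\omega J\Big),\qquad \omega=\frac{\langle(DY+DY^{\mathsf T})Y^\perp,Y\rangle}{|Y|^4}. \tag{7}$$

The two factors multiplying $A$ are bounded by $C(|Y|^{-2}+\kappa)$. Also $A(t')/A(t)\le Ce^{-c(t-t')}$ for $t'\le t$. Integrating (7) and inserting the result in (6) yields

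$$|w|+|\nabla_\Gamma t|\le L^Ce^{-ct}\Big(1+\frac{|\rho'|}{\rho}\Big)+\frac C{|Y|}+C\int_0^t\frac{e^{-c(t-t')}}{|Y(\Gamma(u,t'))|^2}\,dt'. \tag{8}$$

The right side is large near the saddle. However, a bound on $w$ in turn limits how much mass can approach the saddle. For integers $i\ge0$, define
$$I_i=\int_i^{i+1}\!\!\int|Y|^{-4}\rho\,du\,dt,\qquad V_i=\int_i^{i+1}\!\!\int\big(1+\kappa+|w|+|\nabla_\Gamma t|\big)^2\rho\,du\,dt .$$

**Lemma 2.** $I_i+V_i\le C(1+L^Ce^{-ci})$.

Proof: By (8) and the Cauchy-Schwarz inequality,

$$V_i\le L^Ce^{-ci}+C\sum_{j\le i}e^{-c(i-j)}I_j. \tag{9}$$

Apply (5) to $v=\beta(t)\,\zeta\,\eta\arctan(\xi/\eta)\,\nabla_\Gamma\xi$. Here $\eta>0$, $\beta$ is a bump function in $(i,i+1)$, and $\zeta$ is a cutoff in $B_0$ equal to one on $\frac12B_0$. The term in which the arctangent is differentiated is nonnegative. It is at least $\beta/8$ where $\Gamma\in\frac12B_0$ and $|\xi|\le\eta$. The other terms integrate to at most $C\eta V_i^{1/2}$.

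An orbit that stays in $\frac12B_0$ during $[i,i+l]$, with $l\ge1$, has $|\xi|\le Ce^{-11.8l}$ during $[i,i+1]$. Such orbits therefore have $\rho$-probability at most $Ce^{-11.8l}V_i^{1/2}$.

Now fix $i$. For a given orbit, let $l\le i$ be the largest integer such that it stays in $\frac12B_0$ during $[i-l,i]$, with $l=0$ if there is none. By Lemma 1(d), during $[i,i+1]$ one has $|Y|\ge ce^{-2.7l}$ if $l<i$, and $|Y|\ge cL^{-2}e^{-2.7i}$ if $l=i$. In particular $I_0+V_0\le L^C$. Since $4(2.7)-11.8=-1$,

$$I_i\le C+L^Ce^{-i}+C\sum_{l=1}^{i-1}e^{-l}V_{i-l}^{1/2}. \tag{10}$$

Use $V^{1/2}\le\eta V+1/\eta$ with a small fixed $\eta$. Induction on $i$ in (9) and (10) proves the lemma, with a smaller $c$. ∎

Fix $K_1$ so large that, if $t_0\ge K_1\log L$, each term $L^Ce^{-ct}$ above is at most $e^{-ct/2}$ for $t\ge t_0/2$. Let $\chi$ be a smooth probability density with compact support in $(0,\infty)$. Constants may depend on bounds for its support and derivatives. For a function $q(u,t)$ that vanishes unless $t-t_0\in\operatorname{supp}\chi$, put
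$$m_q=\Gamma_*(q\,\rho\,du\,dt).$$
The measure with $q=\chi(t-t_0)$, or any average of such measures over $L$-curves, is called *relaxed, of age* $t_0$.

Following Ruelle (2008), split any vector field $Z$ along the surface as $Z=Z^s+Z^\Gamma$, with $Z^s\in E^s$ and $Z^\Gamma$ tangent. By (F2) and the bound on $\kappa$, both parts and their gradients along the surface are bounded by $C\|Z\|_{C^1}$ for $t\ge t_0$. For a $C^1$ function $G$, (5) gives

$$m_q(Z\cdot\nabla G)=m_q(Z^s\cdot\nabla G)-m_r(G),\qquad r=q\operatorname{div}_\Gamma Z^\Gamma+\langle Z^\Gamma,\nabla_\Gamma q+qw\rangle, \tag{11}$$

where the term containing $Z^s$ is an integral over $(u,t)$.

For a signed measure $m$ on $U$, let $\|m\|$ be its total variation. Let $\|m\|_*$ be the least number $K\ge\|m\|$ such that
$$|m(Z\cdot\nabla G)|\le K\|Z\|_{C^1}\big(\|G\|_\infty+\|DG|_{E^s}\|_\infty\big)$$
for all $C^1$ fields $Z$ and functions $G$ on $U_0$. This norm is of the kind used by Blank, Keller & Liverani (2002). By (11) and Lemma 2,

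$$\|m_q\|_*\le C\big(\|q\|_\infty+\|\nabla_\Gamma q\|_1\big), \tag{12}$$

where $\|\cdot\|_1$ refers to $\rho\,du\,dt$. Thus relaxed measures have $\|m\|_*\le C$.

The same holds for $\mu$. Indeed, take $Y=X$ and, by Fubini's theorem, an $L$-curve almost all of whose points are generic. Cesàro means over $t_0$ of its relaxed measures converge weakly to $\mu$, and the bound passes to the limit.

The next lemma extends mixing to all measures of finite norm. Araújo & Trindade (2023) proved a related statement for Hölder densities, for an open class of flows.

**Lemma 3.** $|m(f\circ\varphi_t)-m(1)\mu(f)|\le Ce^{-ct}\|m\|_*\|f\|_{C^1}$.

Proof: Assume $\mu(f)=0$ and $\|f\|_{C^1}\le1$. A *box* is a $C^{1+\theta}$ chart in $U_0$ that straightens $E^s$. Let $\pi$ be its projection to $\mathbb R^2$ along stable curves. Since these curves contract, any signed measure $\nu$ in a box satisfies

$$|\nu(f\circ\varphi_t)|\le\|\pi_*\nu\|+Ce^{-ct}\|\nu\|. \tag{13}$$

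*Step 1: smoothing.* Let $m$ have $\|m\|_*\le1$ and be supported in a fixed compact part of a box. Put $\bar m=\pi_*m$. The coordinate field $\partial_i$ of $\mathbb R^2$ lifts to a $C^\theta$ field. Mollifying the lift at scale $\sigma$ gives
$$|\bar m(\partial_iG)|\le C\big(\sigma^{\theta-1}\|G\|_\infty+\sigma^\theta\|\nabla G\|_\infty\big).$$
Let $k_\sigma=\sigma^{-2}k(\cdot/\sigma)$ be an even mollifier. Then $\partial_\sigma k_\sigma=-\sum_i\partial_i\big((y_ik)_\sigma\big)$, so $|\partial_\sigma\bar m(k_\sigma*G)|\le C\sigma^{\theta-1}\|G\|_\infty$. Integration in $\sigma$ gives the first of the bounds

$$\|\bar m-k_\sigma*\bar m\|\le C\sigma^\theta,\qquad \|k_\sigma*\bar m\|_{C^1}\le C\sigma^{-3}, \tag{14}$$

and the second is immediate. A similar device appears in Debussche & Romito (2014).

*Step 2: densities in one open set.* Flow the unstable curves of (F3) for a short time. This exhibits $\mu$ as an average of measures with positive densities on surfaces transverse to $E^s$. By countability, a family of positive measure projects over a common disc $\Delta$ in one box, with a common lower bound for the densities. Hence there is a cutoff $\zeta$ such that $\bar\mu=\pi_*(\zeta\mu)$ has density at least $c$ on $\Delta$.

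Let $q$ be a $C^\theta$ density supported in a fixed compact part of this box over $\frac12\Delta$, and let $\bar q$ be its projection. Put $v=\zeta\cdot\big(\bar q/(k_\sigma*\bar\mu)\big)\circ\pi$. By (14), $\|v\|_{C^\theta}\le C\sigma^{-3}\|q\|_{C^\theta}$, and $\pi_*(v\mu)$ is within $C\sigma^\theta\|q\|_{C^\theta}$ of $\bar q$. Apply (13) to $q\,dx-v\mu$ and (F3) to $v$, with $\sigma$ decaying at a small exponential rate. The result is

$$\Big|\int q\cdot f\circ\varphi_t\,dx\Big|\le Ce^{-ct}\|q\|_{C^\theta}. \tag{15}$$

So (15) holds for densities supported in a certain open set $O$ that meets $\Lambda$.

*Step 3: all densities.* Take a smooth $0\le\beta\le1$ supported in $O$ and equal to one on a ball centered on $\Lambda$. Take $t'>0$ so small that an orbit meeting the concentric half-size ball stays in the full ball for time $t'$. For $q$ compactly supported in $\operatorname{int}U_0$, write
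$$q=\sum_{i<l}q\,(\beta\circ\varphi_{it'})\prod_{j<i}(1-\beta\circ\varphi_{jt'})+q\prod_{j<l}(1-\beta\circ\varphi_{jt'}).$$
By (F4), the last term has mass at most $Ce^{-cl}\|q\|_\infty$. The $i$th term, pushed forward by $\varphi_{it'}$, is supported in $O$ and has $C^\theta$ norm at most $Ce^{Ci}\|q\|_{C^\theta}$. Taking $l$ to be a small multiple of $t$ extends (15) to $q$.

*Step 4.* A partition of unity reduces the lemma to the measures of Step 1. Lift $k_\sigma*\bar m$ to a density in the box with $C^\theta$ norm at most $C\sigma^{-3}$. By (13)–(15), $|m(f\circ\varphi_t)|\le C(\sigma^\theta+\sigma^{-3}e^{-ct})$. Choose $\sigma$ as in Step 2. ∎

**Lemma 4.** If $m$ is relaxed, of age $t_0$, then for $0\le t\le t_0$,
$$|m(Z\cdot\nabla(f\circ\varphi_t))|\le Ce^{-ct}\|Z\|_{C^2}\|f\|_{C^1}.$$
The same bound holds for $\mu$, for all $t\ge0$. In particular, $R(Z,f)$ converges.

Proof: It suffices to treat one curve and unit norms. Use (11) with $q=\chi(t-t_0)$ and $G=f\circ\varphi_t$. The stable term is $O(e^{-ct})$ by (F2). Taking $G=1$ shows that $m_r(1)=0$.

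The function $r$ is given explicitly by (6) and the integrated form of (7). For $0\le l\le t_0/2$, define $r_l$ by four changes:

- drop the terms containing $\rho'$ and the initial values of $a$ and $H$;
- integrate (7) over the last $l$ units of time only;
- multiply each negative power of $|Y|$ by a smooth cutoff, zero for $|Y|\le e^{-l}$ and one for $|Y|\ge2e^{-l}$;
- in $\operatorname{div}_\Gamma Z^\Gamma$, mollify the derivative of $E^s$ at scale $e^{-l}$.

By Lemma 2, these changes cost at most $Ce^{-ct_0}$, $Ce^{-cl}$, $Ce^{-2l}$ and $Ce^{-\theta l}$ in $\|\cdot\|_1$. The third estimate uses the fourth moment $I_i$.

During the last $l$ units of time the bending is bounded, so $n$ has two bounded derivatives along the surface. The backward flow over that time has derivative at most $Ce^{Cl}$, and the ratios of $A$ are exponentials of integrals of $J$. The remaining factors $\chi$ and $\chi'$ have gradients bounded by $C|\nabla_\Gamma t|$. Therefore $\|r_l\|_\infty+\|\nabla_\Gamma r_l\|_1\le Ce^{Cl}$. Since $|m_{r_l}(1)|\le Ce^{-cl}$, (12) and Lemma 3 give
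$$|m_r(f\circ\varphi_t)|\le Ce^{-cl}+Ce^{Cl-ct}.$$
Take $l$ to be a small multiple of $t$. For $\mu$, put $Y=X$ and let $t_0\to\infty$, using Lemma 3. ∎

**Proposition 5.** Let $Y$ be the field (4). There are $0<\delta\le1$ and $b\ge p+1$, independent of $L$ and $M$, with the following property. Suppose that $m$ is relaxed, of age at least $b\log(1/h)$, and that

$$|m(Y\cdot\nabla G)|\le h^b\|G\|_{C^1}\quad\text{for all }G\in C^1. \tag{16}$$

Then, for $f\in C^2$ and with $C_0=C(1+\|f\|_{C^2})$,
$$|m(f)-\mu(f)-h^pR(Z,f)|\le C_0h^{p+\delta}.$$

Proof: Put $Z_h=(Y-X)/h^p=Z+O(h)$. Then
$$-\frac d{dt}m(f\circ\varphi_t)=h^p\,m\big(Z_h\cdot\nabla(f\circ\varphi_t)\big)-m\big(Y\cdot\nabla(f\circ\varphi_t)\big).$$
Integrate up to a time $t_1=C\log(1/h)$ at which the exponentials in Lemmas 3 and 4 are below $h^{p+1}$. The last term is at most $Ch^be^{Ct}\|f\|_{C^1}$. For large $b$, therefore,

$$m(f)-\mu(f)=h^p\int_0^{t_1}m\big(Z_h\cdot\nabla(f\circ\varphi_t)\big)\,dt+O(h^{p+1}\|f\|_{C^1}). \tag{17}$$

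Lemma 4 now gives $|m(f)-\mu(f)|\le Ch^p\|f\|_{C^1}$ for every $f\in C^1$. Apply this to the observable $Z_h\cdot\nabla(f\circ\varphi_t)$, and use Lemma 4 again. The integrand in (17) differs from that of $R(Z,f)$ by at most $C\|f\|_{C^2}\min(he^{Ct},e^{-ct})$. The integral of this minimum is $O(h^\delta)$. ∎

## 4. Control of Explosive Numerical Errors

The computed map differs from the flow of $Y$ by only $\varepsilon$. Near the saddle, however, $|Y|$ can be smaller than $\varepsilon$, and this is where Yao's explosive errors appear. Expansion of area survives them. I use it to bound the area of the initial points with wrong averages. Area bounds of this kind are used, without rates, by Crovisier, Yang & Zhang (2020).

Let $T=h\lceil T_*/h\rceil$, with $T_*$ chosen below. Let $g$ perform $T/h$ steps of (3), so that $\|g-\psi_T\|_{C^3}\le\varepsilon$. If errors $e_k$ are present, $g$ changes from block to block. Then $g^j$ denotes the composition, and all estimates are uniform.

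Small pieces of surface will be extended to a standard size, as for the plaque families of Hirsch, Pugh & Shub (1977). A surface of bending at most $3K_0$ is locally the graph of a function $v$ over a tangent plane. Let $Q$ be the quadratic Taylor polynomial of $v$, and $\zeta$ a cutoff. Then $Q+\zeta(\cdot/r)(v-Q)$ extends $v$ from a disc of radius $r/2$ to the whole plane. Its second and third derivatives are bounded in terms of $K_0$ alone, however small $r$ is. Let $K\ge3K_0$ bound the bending of such extensions over the unit disc.

By Lemma 1, $T_*$ can be fixed so that, on admissible surfaces, $g$ reduces bending at most $K$ to bending at most $3K_0$, multiplies areas by at least 4, and has $d\le1/2$ and $d\|\Theta^{-1}\|\le1/2$.

A *plaque* $D$ is a smooth graph over a disc of radius $\varrho$, with slope at most one, admissible tangent planes and bending at most $K$. Write $\lambda D$ for its part over the concentric disc of radius $\lambda\varrho$. If $\varrho$ is small, Lemma 1(a) and the extension above give $r_0>0$ with the following property.

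**(P)** If $D$ is a plaque and $y\in\frac56D$, then $g$ maps the points of $D$ within $r_0$ of $y$ into $\frac12D'$, for some plaque $D'$.

Fix a ball $B$ about the origin so small that $3B$ has diameter less than $r_0$, and that orbits from $3B$ stay in $B_0$ for time $T_*+1$. At points of $3B$, the map $g$ multiplies admissible areas by at least $e^{9T}$, and lengths in admissible planes by at least $e^{-2.7T}$. Put
$$N=\lceil h^{-6b}\rceil,\qquad s=N^{-1/3},\qquad \tau=\lceil T^{-1}\log N\rceil .$$
Finitely many quantities $\varepsilon N^C$ occur below, with exponents independent of $M$. Fix $M$ so that all of them are at most $1/N$. A *long passage* is a run of $\tau$ consecutive points of a $g$-orbit in $B$.

Along any orbit $x_j=g^jx_0$, let $E_j=Dg^jE_0$ with $E_0$ admissible. Since $Dg\,Y=Y\circ g+O(\varepsilon)$ and $d\le1/2$,

$$\operatorname{dist}(Y(x_j),E_j)\le C(2^{-j}+\varepsilon). \tag{18}$$

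**Lemma 6.** Suppose that $x_0,\dots,x_k$, with $k\le N$, contains no long passage. Then for all $j\le k$ the inverse of $Dg^{k-j}:E_j\to E_k$ has norm at most $CN^{5.4}$. If $x_{k-1}\notin B$, its norm is at most $CN^{2.7}$.

Proof: Pull back the normal line of $E_k$ along the orbit. Since $d\|\Theta^{-1}\|\le1/2$, the resulting lines are uniformly transverse to the $E_j$. Let $y_j$ be the projection of $Y(x_j)$ to $E_j$ along these lines. Then $|y_j|\le C$ and $Dg\,y_j=y_{j+1}+O(\varepsilon)$.

By (18), there is a constant $j_0$ such that $|y_j|\ge c$ whenever $j\ge j_0$ and $x_j\notin B$. Call these indices *outer*. Over an interval with no outer index in its interior, the inverse derivative has norm at most $Ce^{2.7T\tau}\le CN^{2.7}$.

At each outer index, complete $y_j$ to an orthogonal basis of $E_j$ of unit area. Between consecutive outer indices, the inverse derivative has matrix
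$$\begin{pmatrix}1&\beta\\0&\beta'\end{pmatrix}+O(\varepsilon N^C),\qquad|\beta|\le CN^{2.7},\quad|\beta'|\le\tfrac12 .$$
The bound on $\beta'$ comes from expansion of area. In any product of the triangular parts, the upper right entry is at most $2CN^{2.7}$, by summing a geometric series. There are at most $N$ factors, so the error terms change the product by $O(\varepsilon N^C)$.

A unit vector at an outer index thus pulls back, at any earlier outer index $j$, to $O(N^{2.7})y_j+O(1)$. Across the adjacent non-outer indices, $y_j$ pulls back to bounded vectors and the remainder grows by at most $CN^{2.7}$. This proves the bound $CN^{2.7}$ from any outer index. Going from $k$ to the last outer index, or to $j$ if there is none, costs at most $CN^{2.7}$. It costs at most $C$ if $x_{k-1}\notin B$. ∎

Now fix $f\in C^\infty$. Let $\chi_0$ be a smooth probability density with compact support in $(0,1)$, and put
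$$\chi=\chi_0*(T^{-1}1_{[0,T]}),\qquad F=\int\chi(t)\,f\circ\psi_t\,dt .$$
With $C_0$ from Proposition 5, define
$$\alpha=\mu(f)+h^pR(Z,f)+2C_0h^{p+\delta},\qquad v=s(F-\alpha),\qquad S_j=\sum_{i<j}v\circ g^i .$$
The goal is to show that $e^{S_j}\to0$ almost everywhere. I first do the estimate with long passages penalized.

Let $D$ be a plaque. Take smooth cutoffs with values in $[0,1]$: $\zeta_0$ is zero on $\frac23D$ and one outside $\frac56D$, while $\zeta$ is one on $B$ and zero outside $2B$. Define
$$P_j=N^2\Big(\zeta_0+\sum_{i=0}^{j-\tau+1}\prod_{l=0}^{\tau-1}\zeta\circ g^{i+l}\Big),\qquad m_j=g^j_*\big(e^{S_j-P_j}\,\mathrm{area}_D\big).$$

**Lemma 7.** $\|m_k\|\le C$ for all $k\le N$, and $\|m_N\|\le Ce^{-N^{1/3}}$.

Proof: For $k\le1/s$ the first bound is trivial. It suffices to prove $\|m_k\|\le e^{-s^2k}\|m_0\|$ for $1/s\le k\le N$. Suppose this fails for some such $k$. Put $\nu_j=m_j/\|m_j\|$ and $\bar\nu=k^{-1}\sum_{j<k}\nu_j$. Since $m_{j+1}\le g_*(e^vm_j)$,
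$$-s^2k<\log\frac{\|m_k\|}{\|m_0\|}\le k\big(\bar\nu(v)+Cs^2\big).$$
Hence

$$\bar\nu(F)\ge\alpha-Cs. \tag{19}$$

Also $\|m_j\|\ge ce^{-CsN}$ for $j\le k$, because the mass grows by at most $e^{Cs}$ in each step.

*The measure $\bar\nu$ is nearly invariant.* Put $d_j=\|v\|_\infty+\log(\|m_j\|/\|m_{j+1}\|)\ge0$. Then $\nu_{j+1}\le e^{d_j}g_*\nu_j$, which implies $\|\nu_{j+1}-g_*\nu_j\|\le2d_j$. By assumption, $\sum_{j<k}d_j\le Csk$. Telescoping, and using $|g^l-\psi_{lT}|\le\varepsilon e^{Cl}$, gives

$$|\bar\nu(G\circ\psi_{lT})-\bar\nu(G)|\le C(ls+\varepsilon e^{Cl})\|G\|_{C^1}. \tag{20}$$

*The measure $\bar\nu$ is nearly an average of $L$-curves.* Let $\log^2N\le j<k$, and regard all functions as defined on $g^jD$. A point with $P_j<N^2$ comes from $\frac56D$ and has made no long passage. By Lemma 6 and the bound on bending, the gradients of $P_j$ and of the logarithm of the density of $m_j$ are at most $C\tau N^{3+5.4}\le N^9$ there. One of its last $\tau$ iterates lies outside $B$, so $|Y|\ge N^{-C}$ at that point. By (18), the angle between $Y$ and the surface is then $O(1/N)$.

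Through each point with $P_j\le N^2/2$, draw the integral curve of the tangent field $n\times Y$ for $|u|\le N^{-10}$. It stays in $\{P_j<N^2\}$. With a bump density of that width it is an $L$-curve, with $L=N^C$. Admissibility follows from the angle bound and Lemma 1(a).

Motion along these curves changes area and density by factors $1+O(1/N)$. Therefore, if $m_j$ is restricted to $\{P_j\le N^2/2\}$ and each point is spread along its curve, the result is at most $(1+C/N)m_j$. The restriction discards mass at most $Ce^{CsN-N^2/2}$, which is negligible against $\|m_j\|$. So $\nu_j$ is within $C/N$, in total variation, of an average of $L$-curves. The omitted indices $j$ form a fraction at most $Cs\log^2N$. Thus some average $\nu'$ of $L$-curves satisfies

$$\|\bar\nu-\nu'\|\le Cs\log^2N. \tag{21}$$

*Conclusion.* Choose an integer $l\le C\log N$ with $lT\ge\max(K_1\log L,\,b\log(1/h))$. Then
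$$m=\int\chi(t)\,(\psi_{t+lT})_*\nu'\,dt$$
is relaxed. With $G_0=\int\chi_0(t)\,G\circ\psi_t\,dt$, integration by parts gives
$$m(Y\cdot\nabla G)=T^{-1}\big[\nu'(G_0\circ\psi_{(l+1)T})-\nu'(G_0\circ\psi_{lT})\big].$$
By (20) and (21), this is $O(s\log^2N)\|G\|_{C^1}$. Since $s\le h^{2b}$, condition (16) holds. In the same way,
$$m(f)=\nu'(F\circ\psi_{lT})=\bar\nu(F)+O(s\log^2N).$$
Proposition 5 gives $\bar\nu(F)\le\alpha-C_0h^{p+\delta}+O(s\log^2N)$. This contradicts (19) for small $h$. ∎

It remains to restore the long passages. Each of them expands area by $N^9$, which is more than the cost of restarting the estimate after it.

**Theorem.** *Let $\Psi_h$ be a one-step method of order $p$ for (1), with $Z$ as in (2). Let $f\in C^\infty(\mathbb R^3)$, and let $\Omega$ be a compact subset of the basin of $\Lambda$. There are positive constants $M,\delta,C,h_0$ with the following property. For every $0<h<h_0$, every error sequence in (3), and Lebesgue almost every $x^{(0)}\in\Omega$,*

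$$\limsup_{n\to\infty}\Big|\frac1n\sum_{k=0}^{n-1}f(x^{(k)})-\mu(f)-h^pR(Z,f)\Big|\le Ch^{p+\delta}. \tag{22}$$

Proof: Let $W_n$ be the supremum of $\int_{\frac12D}e^{S_n}\,d\,\mathrm{area}$ over all plaques and error sequences. It is finite. Let $n\ge2N$. For $x\in\frac12D$, let $k(x)$ be the first $k\ge0$ such that $g^kx,\dots,g^{k+\tau-1}x$ all lie in $3B$. Put $G_k=\{k(x)=k\}$ for $k<N$, and let $G_N$ be the rest of $\frac12D$.

By (P), applied $\tau$ times, $g^\tau G_0$ lies in the central half of a single plaque. The Jacobian of $g^\tau$ on $G_0$ is at least $e^{9T\tau}\ge N^9$. Hence

$$\int_{G_0}e^{S_n}\le CN^{-9}W_{n-\tau}. \tag{23}$$

Now let $x\in G_k$ with $1\le k\le N$. Every run of $\tau$ consecutive iterates up to time $k$ contains a point outside $3B$. If $k<N$, then $g^{k-1}x\notin3B$. Put $r=cN^{-3.7}$ for $k<N$ and $r=cN^{-6.4}$ for $k=N$, with $c$ small.

Follow a path of length at most $r$ in $g^kD$, starting at $g^kx$. As long as all its preimages have length at most $1/N$, the orbits through it start in $\frac23D$ and leave $2B$ in every run of $\tau$ iterates. Lemma 6 then shows that the preimages have length at most $1/(2N)$. By continuity, this holds along the whole path.

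Consequently, on the intrinsic disc of radius $r$ about $g^kx$, one has $P_k=0$, and the density of $m_k$ varies by a bounded factor. By (P), applied $k$ times, this disc lies in the central half of a plaque.

Choose a maximal $r$-separated subset of $g^kG_k$ in the intrinsic metric. The discs of radius $r$ about its points cover $g^kG_k$. Those of radius $r/2$ are disjoint and have area at least $cr^2$. The maxima of the density over the discs therefore sum to at most $Cr^{-2}\|m_k\|$. For $k<N$, (23) applies to the part of $g^kG_k$ in each disc. Lemma 7 gives
$$\int_{G_k}e^{S_n}\le CN^{7.4-9}\,W_{n-k-\tau}\quad(1\le k<N),\qquad \int_{G_N}e^{S_n}\le CN^{12.8}e^{-N^{1/3}}W_{n-N}.$$
Summing over $k$,
$$W_n\le CN^{-0.6}\max_{1\le i\le2N}W_{n-i}\le\tfrac12\max_{1\le i\le2N}W_{n-i}.$$
Hence $\sum_nW_n<\infty$, and $e^{S_n}\to0$ almost everywhere on $\frac12D$. At these points,

$$\limsup_{n\to\infty}\frac1n\sum_{j<n}F(g^jx)\le\alpha. \tag{24}$$

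For small $\varrho$, a fixed neighborhood of $\Lambda$ is covered by finitely many families of central halves of parallel flat plaques. By Fubini's theorem, (24) holds almost everywhere in it. For small $h$, the computation maps $\Omega$ into this neighborhood in a bounded time, by a local diffeomorphism. Discarding those first steps, one obtains (24) for almost every initial point in $\Omega$.

Finally, $\chi$ is smooth with compact support, so the Euler-Maclaurin formula gives
$$F(g^jx^{(0)})=h\sum_k\chi(kh)\,f\big(x^{(jT/h+k)}\big)+O(h^{p+1}).$$
Since $\sum_{j\in\mathbb Z}\chi(t-jT)=1/T$, the average in (24) differs from the average of the first $nT/h$ values $f(x^{(k)})$ by $O(h^{p+1}+1/n)$. This proves the upper bound in (22). Replacing $f$ by $-f$ proves the lower bound. ∎

## 5. Statistics of the Lorenz Attractor

*Linear response.* Let $X_a$ be a $C^\infty$ family of vector fields with $X_0=X$ and $\partial_aX_a|_{a=0}=Z$. For example, any of the three parameters in (1) may vary. Let $\mu_a$ be a physical measure of $X_a$ supported in $U_0$, that is, an invariant probability whose generic points have positive volume.

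**Corollary.** For $f\in C^\infty$, $\ \mu_a(f)=\mu(f)+aR(Z,f)+O(|a|^{1+\delta})$.

Proof: The time-$h$ map of $X_h$ is a one-step method for (1) of order one, with leading error $Z$. With $e_k=0$, its trajectories sample exact solutions of $X_h$. By the trapezoidal rule, their long-time averages differ from the continuous ones by $O(h^2)$. Take for $\Omega$ a compact neighborhood of $U_0$ in the basin. The generic points of $\mu_h$ have positive volume in $\Omega$, so one of them satisfies (22). For negative $a$, use the family $X_{-a}$. ∎

*Sharpness.* Let $f=X\cdot\nabla v$ with $v$ smooth. Then $f\circ\varphi_t=\partial_t(v\circ\varphi_t)$, and Lemma 4 gives
$$\mu(f)=0,\qquad R(Z,f)=-\mu(Z\cdot\nabla v).$$
Some observable therefore has an error of order exactly $h^p$, unless $\operatorname{div}(Z\mu)=0$ in the sense of distributions.

For Euler's method this exception does not occur. In the coordinates of (1), take $v=x_3-x_1^2/20$, so that $f=x_1^2-\frac83x_3$. Here $Z=-\frac12DX\,X$. Since $\mu(X\cdot\nabla f)=0$,
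$$R(Z,f)=-\tfrac12\,\mu\big(D^2v(X,X)\big)=5\,\mu\big((x_2-x_1)^2\big).$$
This is positive, because $\Lambda$ contains the unstable manifold of the origin, which leaves the plane $x_1=x_2$. The value can be checked by summing the exact identity
$$v(\Psi_hx)-v(x)=hf(x)-5h^2(x_2-x_1)^2$$
along a trajectory. Hence at least one of the computed averages of $x_1^2$, the statistic used by Yao, and of $x_3$ has an error of order exactly $h$.

## 6. Conclusion

Computed statistics of the Lorenz equations do depend on the time-step, as Yao (2005) maintained. Their leading dependence is $h^pR(Z,f)$, and it comes entirely from the smooth part of the truncation error. Crossings of the stable manifold of the origin do not affect this term. Contrary to his conclusion, the long-time averages converge to the true ones at the full order of the method, and no shadowing is needed.

The theorem has limits. It locates all limit points of the averages at fixed $h$, but it does not assert that they coincide, and it gives no explicit constants or run lengths. It does not cover multistep or adaptive methods. It allows small errors independent of the initial point, including random ones by Fubini's theorem, but not the state-dependent rounding of actual floating-point arithmetic.
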